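\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\ab}{\operatorname{ab}}

\begin{document}

\title[Ax--Lindemann--Weierstrass in infinite covolume]{Ax--Lindemann--Weierstrass with derivatives and Fuchsian groups of infinite covolume}
\author{Claude}
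\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ax--Lindemann--Weierstrass theorem with derivatives for arbitrary meromorphic functions invariant under a Fuchsian group, with no condition at the cusps or ends. The groups covered include all lattices, their regular covers of polynomial growth, and the group uniformizing the complement of a generic compact subset of the plane. For two arguments we treat every group of divergence type. We also show that the theorem fails for every group of the second kind, and for some groups whose limit set is the whole circle.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about algebraic relations between automorphic functions of a Fuchsian group $\Gamma$ when $\Gamma\backslash\HH$ is not an algebraic curve, or when the functions are not algebraic on it. By an \emph{automorphic function} we mean any $\Gamma$-invariant meromorphic function on the upper half plane $\HH$. Such a function need not satisfy any algebraic differential equation. We say that $\Gamma$ is of the \emph{first kind} if its limit set is $\PP^1(\RR)$, without assuming finite generation.

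If $\Gamma$ is a lattice, let $C(\Gamma)$ be its commensurator $\Comm(\Gamma)$. Otherwise let $C(\Gamma)$ be the set of $c\in\PSL_2(\RR)$ such that $\Gamma\cap c^{-1}\Gamma c$ is of the first kind. Functions $t_1,\dots,t_n$ are \emph{geodesically independent} if they are nonconstant and satisfy no relation $t_j=ct_i$ with $i\ne j$ and $c\in C(\Gamma)$.

Our main theorem concerns two classes of groups, defined in Section~\ref{basic}. The \emph{pinched} groups include the lattices and the groups of surfaces exhausted by finite area pieces with arbitrarily short boundary geodesics. The \emph{nil-periodic} groups are the normal subgroups of lattices with virtually nilpotent quotient in which the parabolic elements have finite order.

\begin{thm}\label{main}
Let $\Gamma$ be a lattice or, more generally, a pinched or nil-periodic Fuchsian group. Let $V$ be an irreducible complex algebraic variety. Suppose that $t_1,\dots,t_n\in\CC(V)$ are geodesically independent and take values in $\HH$ at a smooth point $P$. Then, for any nonconstant automorphic functions $f_1,\dots,f_n$, the $3n$ germs at $P$
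\[
f_1(t_1),\ f_1'(t_1),\ f_1''(t_1),\ \dots,\ f_n(t_n),\ f_n'(t_n),\ f_n''(t_n)
\]
are algebraically independent over $\CC(V)$.

More precisely, let $\cA$ be the $\CC$-algebra generated by all automorphic functions and all their derivatives. Then the map
\[
\CC(V)\otimes\cA^{\otimes n}\longrightarrow\{\text{meromorphic germs at }P\},\qquad
r\otimes a_1\otimes\dots\otimes a_n\longmapsto r\prod_i a_i(t_i),
\]
is injective.
\end{thm}

The second assertion says that every algebraic relation is generated by relations which hold identically in one variable. For instance, if the $f_i$ satisfy no algebraic differential equation, then all the $f_i^{(k)}(t_i)$, $k\ge0$, are algebraically independent over $\CC(V)$. This applies to $\zeta(j(t))$, where $\zeta$ is the Riemann zeta function.

Casale, Freitag and Nagloo \cite[Theorem 1.1]{CFN} proved the first assertion for a Hauptmodul of a lattice of genus zero. They extended Pila's theorem for the modular function \cite{Pila}. The strongest result for Fuchsian groups that we know of is the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem D]{BCFN}. It allows lattices of any genus and arbitrary formal arguments $t_i$. For Shimura varieties see \cite{KUY,MPT}. All these works assume that the quotient is an algebraic variety and that the functions are algebraic on it. Theorem~\ref{main} drops both assumptions for algebraic arguments. We do not claim an Ax--Schanuel theorem.

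There are also related results of other kinds. The case $n=1$ goes back to Nishioka \cite{Nish}. For lattices, the freedom to use transcendental functions is close in spirit to Yang's equidistribution theorem \cite{Yang} and to the topological Ax--Lindemann theorem of Labourie and Mozes \cite{LM}. Pan \cite{Pan} classified the joinings of horocycle flows on abelian covers. We do not use these results.

For two arguments we can treat every parabolic Riemann surface. This includes the complement in $\PP^1(\CC)$ of any closed set of logarithmic capacity zero with at least three points.

\begin{thm}\label{div}
If $n\le2$, Theorem~\ref{main} holds for every Fuchsian group of divergence type.
\end{thm}

One would like to have Theorem~\ref{main} for all groups of the first kind. This is false, even if every M\"obius relation between the $t_i$ is excluded.

\begin{thm}\label{counter}
Every Fuchsian group of the second kind is contained in a Fuchsian group $\Gamma$ of the first kind with the following property. There are a nonconstant $\Gamma$-automorphic function $f$ and nonconstant rational functions $t_1,t_2$ on an algebraic curve, with values in $\HH$ at some point, such that $f(t_1)=f(t_2)$, although $t_2$ is not a M\"obius function of $t_1$.
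\end{thm}

In particular, a finitely generated Fuchsian group satisfies the conclusion of Theorem~\ref{main} if and only if it is a lattice. We have not been able to decide whether Theorem~\ref{div} holds for $n\ge3$.

The proof has an algebraic half and a dynamical half. The algebraic half is valid for every Fuchsian group. It shows that a relation forces the returns of $(t_1,\dots,t_n)$ to a compact subset of $(\Gamma\backslash\HH)^n$ to lie in finitely many cosets of a proper subgroup of $\PSL_2(\CC)^n$. It adapts the Lie algebra arguments of \cite{CFN} and \cite[Theorem A]{BCFN}, and the idea of exploiting such returns comes from the point counting proofs \cite{Pila,KUY}. The dynamical half produces the returns. In infinite covolume the $n$ coordinates have to be steered back \emph{simultaneously}, and this is the main difficulty.

\section{The basic theory}\label{basic}

\subsection{Three classes of Fuchsian groups}
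We write $d$ for the hyperbolic distance and $o$ for a base point of $\HH$.

\begin{defn}
The group $\Gamma$ is \emph{pinched} if, for every $R>0$ and every compact $K_0\subset\HH$, there is a family of closed convex subsets of $\HH$ such that:
\begin{enumerate}
\item they are disjoint from $K_0$ and at pairwise distance at least $R$;
\item the complement of their union lies in $\Gamma K$ for some compact $K\subset\HH$.
\end{enumerate}
\end{defn}

\begin{exmp}
A lattice is pinched: take deep horodiscs at the cusps. Next suppose that $\Gamma$ is torsion free and that $\Gamma\backslash\HH$ is exhausted by connected finite area subsurfaces with geodesic boundary, the longest boundary geodesic having length tending to $0$. Lift such a subsurface, and take the half planes of its complement together with deep horodiscs at its cusps. By the collar lemma, $\Gamma$ is pinched.

This gives many infinitely generated groups of genus zero. Let $E\subset\CC$ be an infinite compact set. Suppose that for each $\epsilon>0$ it is covered by finitely many open discs $D(a_k,\epsilon r_k)$, where $r_k\le\epsilon$ and the discs $D(a_k,r_k)$ are disjoint. The surrounding annuli have large modulus, so $\PP^1(\CC)\setminus E$ has an exhaustion as above. The condition holds for $E=\{0\}\cup\{1/k!:k\ge1\}$. It also holds for a Baire generic compact set, since for fixed $\epsilon$ it is open in the Hausdorff metric and is satisfied by finite sets.
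\end{exmp}

\begin{defn}
The group $\Gamma$ is \emph{nil-periodic} if it is normal in a lattice $\Lambda$, the quotient $\Lambda/\Gamma$ is virtually nilpotent, and every parabolic element of $\Lambda$ has finite order in $\Lambda/\Gamma$.
\end{defn}

By Gromov's theorem these are the regular covers of finite area surfaces that have polynomial area growth. Examples are all abelian covers of closed surfaces, and the genus zero group uniformizing $\CC\setminus\mathbb Z[\ii]$.

\begin{defn}
The group $\Gamma$ is of \emph{divergence type} if $\sum_{\gamma}e^{-d(o,\gamma o)}=\infty$.
\end{defn}

Such a group is of the first kind. By Myrberg's theorem the Riemann surface $\Gamma\backslash\HH$ has no Green function \cite{Tsuji}. Equivalently, it carries smooth compactly supported functions which equal $1$ on a given compact set and have arbitrarily small Dirichlet integral.

\begin{rem}
If $\Gamma$ is a lattice, every $c\in C(\Gamma)$ produces a relation, so geodesic independence is necessary in Theorem~\ref{main}. The same holds if $\Gamma\subset\PSL_2(\mathbb Z)$. In that case $c$ normalizes $M_2(\mathbb Q)$, so $j(t)$ and $j(ct)$ are algebraically dependent. We do not claim necessity in general.
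\end{rem}

\subsection{Boundary charts}
We shall prove a local form of the theorems, with analytic coefficients. Let $U\subset\CC$ be a disc centred on $\RR$. Put $U^+=U\cap\HH$ and $J=U\cap\RR$, and let $\cO$ be the ring of functions holomorphic near $\overline U$.

A \emph{boundary chart} is a tuple $t=(t_1,\dots,t_n)\in\cO^n$ of functions which are injective near $\overline U$ and real with positive derivative on the real axis. Then $t_i(U^+)\subset\HH$. For $x$ in a compact subinterval of $J$ and $y$ small, $t_i(x+\ii y)$ is at bounded distance from $t_i(x)+\ii y$.

Put $G=\PSL_2(\CC)$. Let $\cR$ be the algebra of meromorphic functions on the connected manifold $\{g\in G:g(0)\in\HH\}$ generated by the $(f\circ g)^{(k)}(0)$, for $f$ automorphic and $k\ge0$. Restriction to the translations $g(s)=s+\tau$ maps $\cR$ onto $\cA$. Thus a chart gives homomorphisms
\begin{equation}\label{ev}
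\cO\otimes\cR^{\otimes n}\twoheadrightarrow\cO\otimes\cA^{\otimes n}\longrightarrow\mathcal M(U^+),
\end{equation}
where $\mathcal M$ denotes meromorphic functions. We call the chart \emph{free} if the composite is injective. Then both maps are injective.

\begin{thm}\label{local}
Suppose that $\Gamma$ is pinched or nil-periodic, or that $\Gamma$ is of divergence type and $n\le2$. Then every geodesically independent boundary chart is free.
\end{thm}

\subsection{Some standard facts}

\begin{fact}[\cite{vdDM}]\label{omin}
A set definable in $\RR_{\rm an}$ is a finite union of connected real analytic submanifolds. The number of connected components is bounded in a definable family.
\end{fact}

\begin{fact}\label{HM}
If $\Gamma$ has infinite covolume, then $\#\{\gamma:d(o,\gamma o)\le R\}=o(e^R)$.
\end{fact}

Indeed, this number is bounded by the integral, over a ball of radius $R+O(1)$, of a fixed matrix coefficient of $L^2(\Gamma\backslash\PSL_2(\RR))$. The coefficient tends to $0$ by the Howe--Moore theorem \cite{HM}.

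\begin{fact}[{\cite[Proposition 3.4]{KM}, in integrated form}]\label{good}
Let $\mathcal P$ be a finite dimensional space of real analytic functions near $x_0\in\RR$. There are an interval $J_0$ around $x_0$ and $C,\alpha>0$ such that
\[
\frac1{|I|}\int_I|P|^{-\alpha}\le C\,\bigl(\sup_I|P|\bigr)^{-\alpha}
\]
for every nonzero $P\in\mathcal P$ and every interval $I\subset J_0$.
\end{fact}

\begin{fact}[\cite{Gui}]\label{ballbox}
Let $Q$ be a lattice in a simply connected nilpotent Lie group, whose Lie algebra $\mathfrak n$ has lower central series $(\mathfrak n^k)$. Write $\mathfrak n=\bigoplus V_k$ with $\mathfrak n^k=V_k\oplus\mathfrak n^{k+1}$. If $q=\exp\sum X_k\in Q$ with $X_k\in V_k$, then the word length of $q$ satisfies $1+|q|\asymp1+\max_k|X_k|^{1/k}$.
\end{fact}

\section{A criterion for a general Fuchsian group}

In this section $\Gamma$ is arbitrary and $t$ is a boundary chart. We consider closed subgroups $M\subset G^n$ of two types:
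\begin{enumerate}
\item[(a)] $M=\{g:g_i\in B\}$, for an index $i$ and a Borel subgroup $B\subset G$;
\item[(b)] $M=\{g:g_j=cg_ic^{-1}\}$, for indices $i\ne j$ and some $c\in G$.
\end{enumerate}
Every proper Lie subalgebra of $\mathfrak g^n=\mathfrak{sl}_2(\CC)^n$ lies in the Lie algebra of such a group. If it fails to surject onto some factor, we are in case (a). Otherwise, by the Goursat--Ribet lemma, its projection to some pair of factors is the graph of an automorphism, and automorphisms of $\mathfrak{sl}_2(\CC)$ are inner.

\begin{prop}\label{cosets}
If $t$ is not free, there is a subgroup $M$ of type {\rm(a)} or {\rm(b)} such that, for every closed disc $K\subset\HH$, the following hold.
\begin{enumerate}
\item The elements $\gamma\in\Gamma^n$ with $t(U^+)\cap\gamma K^n\ne\emptyset$ lie in finitely many cosets $M\gamma$.
\item There is $\nu$ such that, for all $\tau\in\HH$ outside a countable set, the elements $\gamma\in\Gamma^n$ with $t(U^+)\cap\gamma(\{\tau\}\times K^{n-1})\ne\emptyset$ lie in at most $\nu$ cosets $M\gamma$.
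\end{enumerate}
The second assertion holds with any coordinate in place of the first.
\end{prop}

\begin{proof}
Let $\mathcal D=\{(v,g)\in U\times G^n:g_it_i(v)\in\HH\text{ for all }i\}$. Composing $g_i$ with the translation by $t_i(v)$ shows that $\mathcal D$ is connected. It also identifies $\cO\otimes\cR^{\otimes n}$ with the ring $\mathcal B$ of meromorphic functions on $\mathcal D$ generated by $\cO$ and the functions
\[
(f\circ g_i)^{(k)}(t_i(v)).
\]
The map \eqref{ev} becomes $F\mapsto F(v,1)$. Let $\mathfrak p\ne0$ be its kernel.

The elements of $\mathcal B$ are invariant under left multiplication by $\Gamma^n$. The ring $\mathcal B$ and the ideal $\mathfrak p$ are stable under $\partial_v$. For $\xi\in\mathfrak g^n$, let $X_\xi$ be the left invariant vector field on $G^n$; it commutes with $\partial_v$. It preserves $\mathcal B$, because it sends $f\circ g_i$ to $(f\circ g_i)'$ times a polynomial of degree at most two.

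For $F\in\mathfrak p$ consider the covector $dF:\xi\mapsto(X_\xi F)(v,1)$. These covectors span a subspace of $\mathcal M(U^+)\otimes(\mathfrak g^n)^*$, of dimension $r$ say, which is stable under $d/dv$. Its reduced echelon basis is therefore constant. So its annihilator in $\mathfrak g^n$, which is the Lie algebra
\[
\mathfrak h=\{\xi:X_\xi\mathfrak p\subset\mathfrak p\},
\]
has codimension $r$. By Taylor's formula, each $F\in\mathfrak p$ vanishes at $(v,\exp\xi)$ for small $\xi\in\mathfrak h$, whenever $F$ is regular at $(v,1)$. As $\mathfrak p\ne0$, it follows that $\mathfrak h\ne\mathfrak g^n$. Choose $M$ whose Lie algebra contains $\mathfrak h$.

Choose $F_1,\dots,F_r\in\mathfrak p$ and $\xi_1,\dots,\xi_r\in\mathfrak g^n$ with $\Delta=\det(X_{\xi_a}F_b)\notin\mathfrak p$. Only finitely many automorphic functions are involved in these. Let $Z\subset\mathcal D$ be the set where none of them has a pole at any $g_it_i(v)$, and where
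\[
F_1=\dots=F_r=0,\qquad\Delta\ne0 .
\]
Then $Z$ is a $\Gamma^n$-invariant complex manifold of dimension $1+\dim\mathfrak h$. It contains $(v,1)$ for all $v\in U^+$ outside a discrete set $S$.

By dimension, the points $(v',\exp\xi)$ with $\xi\in\mathfrak h$ fill a neighbourhood of such a point $(v,1)$ in $Z$. Hence the holomorphic map
\[
Z\to G^n/M,\qquad(v,g)\mapsto gM,
\]
is constant near $(v,\gamma^{-1})$ for every $\gamma\in\Gamma^n$. It is then constant on the connected component of that point. Thus, for $v,v'\in U^+\setminus S$,
\begin{equation}\label{samecomp}
(v,\gamma^{-1})\text{ and }(v',\gamma'^{-1})\text{ in one component of }Z\ \Longrightarrow\ M\gamma=M\gamma'.
\end{equation}

For (1), enlarge $K$ slightly, so that we may assume $t(v)\in\gamma K^n$ with $v\notin S$. Then $(v,\gamma^{-1})$ lies in $\{(v,g)\in Z:g\,t(v)\in K^n\}$. By the chain rule this set is definable in $\RR_{\rm an}$, since it involves the automorphic functions only on $K$. It has finitely many components by Fact~\ref{omin}, and \eqref{samecomp} gives (1).

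For (2), let $\tau\notin\Gamma t_1(S)$, and use the set $\{(v,g)\in Z:g\,t(v)\in\{\tau\}\times K^{n-1}\}$. Here the automorphic functions in the first coordinate enter only through finitely many numbers $f^{(k)}(\tau)$. Regard these numbers and $\tau$ as parameters. The sets then belong to one definable family, and Fact~\ref{omin} gives a uniform bound.
\end{proof}

\begin{defn}
A point $x\in J$ is \emph{recurrent} if there are a compact $K\subset\HH$ and a sequence $v_m\to x$ in $U^+$ with $t(v_m)\in(\Gamma K)^n$ for all $m$.
\end{defn}

\begin{thm}\label{criterion}
Suppose that $t$ is not free and that the recurrent points are dense in $J$. Then the group $M$ of Proposition~\ref{cosets} is of type {\rm(b)}, with $c\in\PSL_2(\RR)$ and $t_j=ct_i$. Moreover $\Gamma\cap c^{-1}\Gamma c$ is of the first kind.
\end{thm}

\begin{proof}
Let $x$ be recurrent, with $t(v_m)\in\gamma^{(m)}K^n$. By Proposition~\ref{cosets}(1), after passing to a subsequence, $\gamma^{(m)}=\mu^{(m)}\gamma$ with $\gamma$ fixed and $\mu^{(m)}\in M\cap\Gamma^n$. Then $\mu^{(m)}_kp\to t_k(x)$ for each $k$ and each point $p$ of hyperbolic $3$-space.

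In case (a), $t_i(x)$ is a limit point of the elementary group $\Gamma\cap B$. There are at most two such points, which contradicts density.

In case (b), $\mu_j^{(m)}=c\mu_i^{(m)}c^{-1}$ gives $t_j(x)=ct_i(x)$. By density $t_j=ct_i$. Thus $c$ is real and increasing on an interval, so $c\in\PSL_2(\RR)$. Finally $\mu_i^{(m)}\in\Gamma\cap c^{-1}\Gamma c$. The limit set of this group therefore contains the interval $t_i(J)$, and so is the whole circle.
\end{proof}

\section{The proof of recurrence}

\subsection{Lattices}

\begin{prop}\label{lattice}
Theorem~\ref{local} holds when $\Gamma$ is a lattice.
\end{prop}

\begin{proof}
Let $J'\subset J$ be a compact interval. Take an invariant family of disjoint horodiscs at the cusps, and shrink each by hyperbolic distance $s$. On a horizontal line, a shrunken horodisc cuts a chord at most $e^{-s/2}$ times as long as the chord of the original one. The original chords are disjoint, and those meeting a bounded interval become uniformly short as the line approaches $\RR$. Taking $s$ large, we obtain a compact $K$ such that, for all small $y$,
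\begin{equation}\label{half}
\bigl|\{x\in J':t(x+\ii y)\in(\Gamma K)^n\}\bigr|\ge|J'|/2 .
\end{equation}
So the recurrent points are dense. If $t$ is not free, Theorem~\ref{criterion} gives $t_j=ct_i$. It remains to show that $c\in\Comm(\Gamma)$.

Each translate $\gamma_iK$ accounts for measure $O(y)$ in \eqref{half}. So there are $\gg1/y$ elements $\gamma$ as in Proposition~\ref{cosets}(1), with distinct $\gamma_i$ and with $d(o,\gamma_io)\le\log(1/y)+O(1)$. These $\gamma_i$ lie in a fixed finite set of right cosets of $\Gamma'=\Gamma\cap c^{-1}\Gamma c$. By Fact~\ref{HM}, $\Gamma'$ is a lattice. Hence $c\in\Comm(\Gamma)$.
\end{proof}

For groups of infinite covolume, Theorem~\ref{criterion} reduces Theorem~\ref{local} to the density of recurrent points.

\subsection{Pinched groups}
The following argument is of the kind used in Schmidt's game \cite{Schmidt}.

\begin{prop}\label{pinched}
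If $\Gamma$ is pinched, the recurrent points of any boundary chart are dense.
\end{prop}

\begin{proof}
Fix $x_0\in J$ and a small $y_0>0$, and choose $A$ with $A^{-1}\le t_i'\le A$ on $J$. Put $w_i(x,y)=t_i(x)+\ii y$. A \emph{move} replaces $(x,y)$ by $(x+sy,y/b)$, where $s\in[0,1]$ and $b\ge2$ is fixed below.

After normalizing $w_i$ to $\ii$, a move sends it to $\sigma_i(s)+\ii/b$, where $\sigma_i(0)=0$ and $A^{-1}\le\sigma_i'\le A$. The distance travelled lies between $\log b$ and $L=\log b+A$. The direction of travel varies with $s$ at a speed bounded below independently of $b$, through a total angle less than $\pi$. So there is $\theta_0\in(0,\pi/2)$, depending only on $A$ and $n$, with the following property. Given one direction at each $w_i$, some move makes an angle at least $\theta_0$ with each of them.

Choose $D$ with $\tanh D>\cos\theta_0$, and then $b$ with $\cosh(\log b)(\tanh D-\cos\theta_0)\ge1$. Suppose that a point is at distance $\delta\ge D$ from a closed convex set. That set lies in a half plane at the same distance. Let the point travel a distance $\ell\ge\log b$, at an angle $\theta\ge\theta_0$ from the direction to the set. Its new signed distance $\delta'$ to the half plane satisfies
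\[
\sinh\delta'=\sinh\delta\cosh\ell-\cosh\delta\sinh\ell\cos\theta\ge\cosh\delta\cosh\ell\,(\tanh\delta-\cos\theta_0)\ge\cosh\delta .
\]
Hence $\delta'\ge D$.

Take the convex sets given by the definition of a pinched group, with $R>2(D+L)$ and with $K_0$ the $D$-neighbourhood of the points $w_i(x_0,y_0)$. At any stage at most one of these sets is within $D+L$ of a given $w_i$. So we can move forever while keeping every $w_i$ at distance at least $D$ from all of the sets, and hence in $\Gamma K$. The limit of the resulting sequence is a recurrent point in $[x_0,x_0+2y_0]$.
\end{proof}

\subsection{Nil-periodic groups}

\begin{prop}\label{nil}
If $\Gamma$ is nil-periodic and $t$ is geodesically independent, the recurrent points are dense.
\end{prop}

The proof occupies the rest of this section. We may assume that $\Gamma$ has infinite index in $\Lambda$. For $c\in\Comm(\Lambda)$, the group $\Gamma\cap c^{-1}\Gamma c$ is normal in the lattice $\Lambda\cap c^{-1}\Lambda c$, with virtually nilpotent quotient. It is therefore of the first kind. Thus
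\begin{equation}\label{nocomm}
t_j\ne ct_i\qquad\text{for all }i\ne j\text{ and }c\in\Comm(\Lambda).
\end{equation}
Recurrence for a subgroup implies recurrence for $\Gamma$. So, passing to subgroups of finite index, we may assume that $\Lambda$ is torsion free and that $\Lambda/\Gamma$ is torsion free and nilpotent. Then all parabolic elements lie in $\Gamma$.

The group $Q=(\Lambda/\Gamma)^n$ is a lattice in a simply connected nilpotent Lie group $N$. Write $\ab:N\to N/[N,N]=(\RR^e)^n$ for the projection. The corresponding homomorphism $\ab_1:\Lambda\to\RR^e$ kills the parabolic elements. So it is given by the periods of real parts of cusp forms of weight two. Integrating these forms gives a harmonic map $u:\HH\to\RR^e$ with
\[
u(\lambda\tau)=u(\tau)+\ab_1(\lambda)\qquad(\lambda\in\Lambda).
\]
It is Lipschitz for the hyperbolic metric, and its components are linearly independent modulo constants. Put
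\[
\varphi(v)=\bigl(u(t_1(v)),\dots,u(t_n(v))\bigr).
\]

Near a given point of $J$, fix a compact interval $J_0$ and an exponent $\alpha$ for which Fact~\ref{good} applies to all the spaces spanned by $1,t_i,t_j,t_it_j$. We consider the $b$-adic subintervals $I$ of $J_0$, for an integer $b$ chosen below. Each has $b$ children $I'$, and $\EE$ denotes the average over descendants of $I$ chosen uniformly at random. Statements about \emph{short} intervals hold once $|I|$ is small enough. Let $x_I$ be the midpoint of $I$, and put
\[
z_I=x_I+\ii|I|,\qquad g_{i,I}(\tau)=t_i(x_I)+|I|\,t_i'(x_I)\,\tau .
\]

Near $J_0$ we have $|\nabla\varphi(x+\ii y)|=O(1/y)$. By the Cauchy--Riemann equations, the average of $\varphi(x+\ii y)$ over $x\in I$ has $y$-derivative $O\bigl((1+\log(|I|/y))/|I|\bigr)$ for $y\le|I|$. So this average has a limit $\varphi_I$ as $y\to0$, and $\varphi_I=\varphi(z_I)+O(1)$. The $\varphi_I$ form a martingale with bounded increments. This is Makarov's Bloch martingale \cite{Mak}.

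We first construct a Margulis function, in the manner of \cite{EM}. It keeps us away from the cusps and from the places where the martingale degenerates. For $c\in\PSL_2(\RR)$ put
\[
\rho^{ij}_c(I)=|I|^{-1}\sup_I|ct_i-t_j|\in[0,\infty].
\]
For $i\ne j$ and $c\in\Comm(\Lambda)$ define
\[
\Theta_0=\sum_i\max\Bigl(1,\sup_{\lambda\in\Lambda\setminus\{1\}}(\rho^{ii}_\lambda)^{-\alpha}\Bigr),\qquad
\Theta_{ijc}=\max\Bigl(1,\sup_{c'\in c\Lambda}(\rho^{ij}_{c'})^{-\alpha}\Bigr).
\]
These are finite, by discreteness and \eqref{nocomm}.

\begin{lem}\label{drift}
If $b$ is large, there is $B\ge1$ such that, for all short $I$ and all $i,j,c$,
\[
\EE\,\Theta_0(I')\le\tfrac14\Theta_0(I)+B,\qquad
\EE\,\Theta_{ijc}(I')\le\tfrac14\Theta_{ijc}(I)+B\,\Theta_0(I).
\]
\end{lem}

\begin{proof}
In the coordinate $s=(x-x_I)/|I|$ we have $g_{i,I}^{-1}t_i=s+O(|I|)$. So, for short $I$, the number $\rho_c(I)=\rho^{ij}_c(I)$ is small exactly when $g_{j,I}^{-1}cg_{i,I}$ is close to the identity. Here ``small'' refers to thresholds independent of $b$ and $c$.

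Write $ct_i-t_j=P/(c_{21}t_i+c_{22})$, with $P$ in the span of $1,t_i,t_j,t_it_j$. When $\rho_c(I)$ is small, the denominator varies on $I$ by a factor at most $2$. Fact~\ref{good} then gives
\begin{equation}\label{contract}
\EE\,\rho_c(I')^{-\alpha}\le Cb^{-\alpha}\rho_c(I)^{-\alpha},
\end{equation}
with $C$ independent of $b$.

Conversely, suppose that $\rho_c(I')\le\rho_1$ for some child $I'$. The affine maps $g_{i,I}^{-1}g_{i,I'}$ and $g_{j,I}^{-1}g_{j,I'}$ are bounded in terms of $b$ and differ by $O(|I|)$. So if $\rho_1=\rho_1(b)$ is small enough, $\rho_c(I)$ is small. Then \eqref{contract} gives
\begin{equation}\label{double}
\rho_c(I)\le C_b\,\rho_c(I').
\end{equation}
In particular, elements for which $\rho_c(I)$ is not small contribute at most $\rho_1^{-\alpha}$ on the children.

By the Margulis lemma, the elements $\lambda\ne1$ with $\rho^{ii}_\lambda(I)$ small are powers $p^k$ of a single parabolic element $p$. The formula for a parabolic one-parameter group gives $\rho^{ii}_{p^k}\asymp|k|\rho^{ii}_p$ on $I$ and on its children. Applying \eqref{contract} to $p$, with $b$ large, gives the first inequality.

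For the second, let $c_*\in c\Lambda$ minimize $\rho_{c_*}(I)$. Its contribution is bounded by \eqref{contract}, or by $\rho_1^{-\alpha}$. Suppose that another element $c'\in c\Lambda$ has $\rho_{c'}(I')\le\rho_1$. Then $\lambda=c_*^{-1}c'$ lies in $\Lambda\setminus\{1\}$. Since $c_*^{-1}$ has bounded derivative near $t_j(I)$, estimate \eqref{double} gives
\[
\rho^{ii}_\lambda(I)\le C\rho_{c'}(I)\le CC_b\,\rho_{c'}(I').
\]
So the contribution of $c'$ is at most a constant times $\Theta_0(I)$.
\end{proof}

Fix such $b$ and $B$. If $I$ is short and $\Theta_0(I)\le20B$, then $g_{i,I}^{-1}\Lambda g_{i,I}$ meets a fixed neighbourhood of the identity trivially. So there is a compact semialgebraic set $\mathcal K\subset\PSL_2(\RR)$ with $g_{i,I}\in\Lambda\mathcal K$ for all such $I$ and all $i$.

Let $\mathcal E$ be the set of $g\in\PSL_2(\RR)^n$ for which $\sum_i\langle w_i,u(g_i\tau)\rangle$ is constant for some nonzero $w\in(\RR^e)^n$. It is the zero set of a real analytic function, namely the Gram determinant of the gradients over a fixed disc.

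Differentiating the condition gives a relation $\sum_i g_i'\cdot\omega_i\circ g_i=0$, where the $\omega_i$ are cusp forms for $\Lambda$, not all zero. A nonzero cusp form is a nonconstant element of the algebra $\cA$ of $\Lambda$. So Proposition~\ref{lattice} shows that every $g\in\mathcal E$ has $g_jg_i^{-1}\in\Comm(\Lambda)$ for some $i\ne j$.

The group $\Comm(\Lambda)$ is countable, and $\mathcal E\cap\mathcal K^n$ is a finite union of connected analytic manifolds. By Baire's theorem, each of these manifolds satisfies one equation $g_j=cg_i$. Let $\mathcal C$ be the union of the double cosets $\Lambda c\Lambda$ so obtained. It is a finite union of cosets $c\Lambda$. Put
\[
\Theta=\Theta_0+\epsilon\sum_{i\ne j}\ \sum_{c\Lambda\subset\mathcal C}\Theta_{ijc}.
\]
For $\epsilon>0$ small enough, Lemma~\ref{drift} gives
\begin{equation}\label{theta}
\EE\,\Theta(I')\le\tfrac12\Theta(I)+B .
\end{equation}
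Call $I$ \emph{good} if $\Theta(I)\le20B$. By \eqref{theta}, every short interval has good descendants. If $I$ is short and good, then at least $4/5$ of its descendants of any generation $m\ge4$ are good.

\begin{lem}\label{steer}
There are $\kappa>0$ and $L$ with the following property. For every short good $I$ and every unit vector $w$, some good descendant $I^*$ of $I$, at most $L$ generations below it, satisfies
$\langle w,\varphi_{I^*}-\varphi_I\rangle\le-\kappa$.
\end{lem}

\begin{proof}
We first claim that there is $\kappa_0>0$ such that, for all short good $I$ and unit vectors $w$,
\begin{equation}\label{grad}
\sup_{d(z,z_I)\le1}\operatorname{Im}z\,\bigl|\nabla\langle w,\varphi\rangle(z)\bigr|\ge\kappa_0 .
\end{equation}
Otherwise, along a sequence of good intervals with $|I|\to0$, we have $\lambda_ig_{i,I}\to g_i$ for suitable $\lambda_i\in\Lambda$, with $g\in\mathcal E\cap\mathcal K^n$. Then $g_j=cg_i$ for some $i\ne j$ and $c\in\mathcal C$. The elements $c'=\lambda_j^{-1}c\lambda_i\in\mathcal C$ satisfy $\rho^{ij}_{c'}(I)\to0$. This contradicts $\Theta(I)\le20B$.

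Let $I_m$ denote a random descendant of generation $m$. We next claim that there are $m$ and $\kappa_1>0$ such that, for all short good $I$ and unit vectors $w$,
\begin{equation}\label{var}
\EE\langle w,\varphi_{I_m}-\varphi_I\rangle^2\ge\kappa_1 .
\end{equation}
The left side increases with $m$. So if the claim fails, there is a sequence of pairs $(I,w)$, with $|I|\to0$, along which it tends to $0$ for every $m$. A subsequence of the functions $\langle w,\varphi(x_I+|I|\tau)-\varphi(z_I)\rangle$ converges to a harmonic function $h$ on $\HH$ with $|\nabla h|=O(1/\operatorname{Im}\tau)$. The martingale of $h$ on $[-\frac12,\frac12]$ is constant.

Let $H$ be holomorphic with $\operatorname{Re}H'=h$. Then $H$ is continuous up to $\RR$, and $\operatorname{Re}H$ is affine on $[-\frac12,\frac12]$. By reflection, $\nabla h$ is bounded near $[-\frac14,\frac14]$. On the other hand, in every generation $m\ge4$ some good descendant of $I$ meets the middle third of $I$. By \eqref{grad}, there are points arbitrarily close to $[-\frac16,\frac16]$ where $\operatorname{Im}\tau\,|\nabla h|\ge\kappa_0$. This contradiction proves \eqref{var}.

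Let $T$ be the first generation $\ge m$ at which the random descendant is good. On intervals which are not good, \eqref{theta} gives $\EE\,\Theta(I')\le\frac{11}{20}\Theta(I)$. Since $\Theta\ge1$, the time $T$ has an exponential tail, uniformly in $I$.

Put $X=\langle w,\varphi_{I_T}-\varphi_I\rangle$. By optional stopping, $\EE X=0$ and $\EE X^2\ge\kappa_1$, while $\EE X^4=O(1)$. By H\"older's inequality, $\EE\max(-X,0)=\frac12\EE|X|$ is at least a positive constant $2\kappa$. For a fixed large $L$, the event $T>L$ contributes at most $\kappa$ to this expectation. So some outcome has $T\le L$ and $X\le-\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nil}]
For a short good $I$, choose $\lambda\in\Lambda^n$ with $g_{i,I}\in\lambda_i\mathcal K$, and let $q(I)$ be its image in $Q$. Then $\ab q(I)=\varphi_I+O(1)$. If $I^*$ is as in Lemma~\ref{steer}, then $q(I)^{-1}q(I^*)$ lies in a fixed finite set.

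Let $\ell=|q(I)|$. We show that if $\ell$ exceeds a constant $\ell_0$, then $I$ has a good descendant with $|q|\le\ell/2$.

Choose a path $h_0=q(I),h_1,\dots,h_k=1$ in $Q$, with $k=O(\ell)$, whose consecutive terms are equal or differ by a generator. By repeating each term a bounded number of times, we can also choose points $p_r=\ab h_r+O(1)$ with $|p_{r+1}-p_r|\le\kappa/2$.

Put $I^0=I$. Obtain $I^{r+1}$ from $I^r$ by Lemma~\ref{steer}, with $w$ in the direction of $e_r=\varphi_{I^r}-p_r$. Then
\[
|e_{r+1}|^2\le|e_r|^2-\kappa|e_r|+O(1),
\]
so $e_r=O(1)$. Hence $h_r^{-1}q(I^r)=n_ra_r$, where $n_r\in Q\cap[N,N]$ and $a_r$ lies in a fixed finite set. We take $n_0=a_0=1$. With $s_r=h_{r+1}^{-1}h_r$ we get
\[
n_{r+1}=s_rn_rs_r^{-1}\,n_r',
\]
where $n_r'$ lies in a fixed finite subset of $[N,N]$. So $n_k$ is a product of $O(\ell)$ conjugates of such elements, by elements of length $O(\ell)$.

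In the notation of Fact~\ref{ballbox}, put $\|X\|=\max_a\ell^{-a}|X_a|$ on $\mathfrak n$. The bracket is bounded for this norm, uniformly in $\ell\ge1$. The logarithms of the conjugating elements have norm $O(1)$, and those of the $n_r'$ have norm $O(\ell^{-2})$. So each conjugate has a logarithm of norm $O(\ell^{-2})$. The Campbell--Hausdorff formula now gives $\|\log n_k\|=O(\ell^{-1})$. If $N$ has nilpotency class $s$, Fact~\ref{ballbox} yields
\[
|q(I^k)|=|n_ka_k|=O(\ell^{1-1/s}).
\]
This is at most $\ell/2$ for large $\ell$.

By iteration, every short interval has a good descendant $I$ with $|q(I)|\le\ell_0$. For these, $t(z_I)\in(\Gamma K)^n$ with a fixed compact $K$. So every point of $J_0$ is recurrent.
\end{proof}

\section{Groups of divergence type}

We now finish the proof of Theorem~\ref{local}. Let $\Gamma$ be of divergence type. By Proposition~\ref{lattice} we may assume that it is not a lattice. If $n=1$, every point of $J$ is recurrent because $\Gamma$ is of the first kind, and Theorem~\ref{criterion} applies.

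Let $n=2$, and suppose that $t$ is geodesically independent but not free. Take $M$ from Proposition~\ref{cosets}. After renumbering, either $M=\{g_1\in B\}$ or $M=\{g_2=cg_1c^{-1}\}$.

\begin{lem}\label{finite}
There is a disc $U_1\subset U$, centred on $J$, with the following property. For each $r$ there is a finite set $\Phi\subset\Gamma$ such that $\mu_1\in\Phi$ whenever $\mu\in M\cap\Gamma^2$ and
\[
d(\mu_kt_k(v),t_k(v'))\le r\quad(k=1,2)\qquad\text{for some }v,v'\in U_1^+ .
\]
\end{lem}

\begin{proof}
Suppose that $M$ is of type (a), or of type (b) with $t_2=ct_1$. Then the projection of $M\cap\Gamma^2$ to the first factor is not of the first kind; in the second case this is geodesic independence. Choose $U_1$ with $t_1(\overline{U_1})$ in its domain of discontinuity. The assertion follows from proper discontinuity.

Otherwise $M$ is of type (b), and we can choose $U_1$ with $t_1(\overline{U_1})$ and $c^{-1}t_2(\overline{U_1})$ disjoint. View $\HH$ as a plane in hyperbolic $3$-space, and consider there the points $t_1(v)$ and $c^{-1}t_2(v)$. Both are at distance $\log(1/\operatorname{Im}v)+O(1)$ from a base point. As $\operatorname{Im}v\to0$ they approach disjoint compact subsets of the sphere at infinity. Hence their midpoint $m(v)$ stays in a compact set.

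Since $\mu_1=c^{-1}\mu_2c$, the element $\mu_1$ moves each of the two points attached to $v$ to within $r$ of the corresponding point attached to $v'$. By convexity of the distance, $d(\mu_1m(v),m(v'))\le r$. This leaves finitely many possibilities for $\mu_1$.
\end{proof}

Choose $a,b\in\Gamma$ freely generating a Schottky group, and a closed disc $K$ whose interior contains $o$, $ao$ and $bo$. Put $Y=\Gamma\backslash\HH$ and
\[
\Omega=\{v\in U_1^+:t_2(v)\in\Gamma K\},\qquad\pi:\Omega\to Y,\quad\pi(v)=\Gamma t_1(v).
\]

Suppose that $t(v)\in\gamma(\{\tau\}\times K)$ and $t(v')\in\mu\gamma(\{\tau\}\times K)$, with $v,v'\in\Omega$ and $\mu\in M\cap\Gamma^2$. Then $t_1(v')=\mu_1t_1(v)$, and $\mu_1\in\Phi$ by Lemma~\ref{finite} with $r=\operatorname{diam}K$. So Proposition~\ref{cosets}(2) shows that, outside a countable set, the fibres of $\pi$ have at most $\nu|\Phi|$ points. In the same way, Proposition~\ref{cosets}(1) shows that the preimage under $\pi$ of a compact set is relatively compact in $\HH$.

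The discs $wK$, for positive words $w$ in $a$ and $b$, accumulate only on a nowhere dense subset of the circle. Since $\Gamma$ is of the first kind, some $\delta\in\Gamma$ moves all of them into $t_2(U_1^+)$.

Let $\psi$ be a smooth compactly supported function on $Y$, equal to $1$ on $\pi(t_2^{-1}(\delta K))$. Let $\chi_w$ be the mean of $\psi\circ\pi\circ t_2^{-1}$ over $\delta wK$. Then $\chi_w=1$ for the empty word, and $\chi_w=0$ for all long words. The discs have bounded overlap, and the disc of $w$ meets those of $wa$ and $wb$ in sets of fixed positive area. The Poincar\'e inequality and the conformal invariance of the Dirichlet integral give
\[
\sum_w\bigl((\chi_w-\chi_{wa})^2+(\chi_w-\chi_{wb})^2\bigr)\le C\int_\Omega|\nabla(\psi\circ\pi)|^2\le C\nu|\Phi|\int_Y|\nabla\psi|^2 ,
\]
with $C$ independent of $\psi$.

The left side is at least $1$. To see this, average $\chi_w$ over the words of each length, and apply the Cauchy--Schwarz inequality with $\sum_{k\ge1}2^{-k}=1$. The right side can be made arbitrarily small, because $Y$ has no Green function. This contradiction completes the proof of Theorem~\ref{local}.

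\section{The Ax--Lindemann--Weierstrass theorem}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{div}]
Let $\Xi$ be a nonzero element of $\CC(V)\otimes\cA^{\otimes n}$ whose germ at $P$ vanishes.

We first reduce to the case of a curve. By Bertini's theorem, any finite set of points of an affine open subset of $V$ lies on an irreducible curve. Expand $\Xi$ in a basis of $\cA^{\otimes n}$. Choose one point near $P$ at which the coefficients are regular and not all zero. Add points witnessing that each $t_i$ is nonconstant. For each pair $t_i,t_j$ not related by any M\"obius map, add four points witnessing this. On a curve through all these points the hypotheses persist, and $\Xi$ restricts to a nonzero relation. So we may assume that $V$ is a smooth projective curve.

We argue by induction on $n$, the case $n=0$ being trivial. Let $W$ be the component containing $P$ of the open set where all the $t_i$ lie in $\HH$. The relation holds throughout $W$. Its boundary $\partial W$ is infinite, since $t_1$ takes values in the lower half plane. Choose $p\in\partial W$ which is not a pole or a critical point of any $t_i$, and not an isolated intersection point of two of the real algebraic curves $t_i^{-1}(\RR)$.

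The set $E=\{i:t_i(p)\in\RR\}$ is nonempty. The curves $t_i^{-1}(\RR)$, for $i\in E$, coincide near $p$, and $W$ lies on the side where all these $t_i$ are in $\HH$. Using one of them as a coordinate, $(t_i)_{i\in E}$ is a geodesically independent boundary chart near $p$. For $i\notin E$ we have $t_i(p)\in\HH$.

Write $\Xi=\sum_k\Psi_k\otimes\Xi_k$, where the $\Xi_k\in\cA^{\otimes E}$ are linearly independent and the $\Psi_k$ involve only $\CC(V)$ and the remaining factors. Each $\Psi_k$ defines a meromorphic germ at $p$. Clear denominators and apply Theorem~\ref{local}: all these germs vanish. By induction every $\Psi_k$ is zero. So $\Xi=0$, a contradiction. This proves injectivity.

It remains to see that $f,f',f''$ are algebraically independent over $\CC$ for a nonconstant automorphic $f$. M\"obius maps realize all invertible $2$-jets. So the three functions $(f\circ g)^{(k)}(0)$, $k=0,1,2$, are algebraically independent in $\cR$. By Theorem~\ref{local} with $n=1$, the map $\cR\to\cA$ is an isomorphism.
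\end{proof}

\section{A counterexample of the first kind}

We prove Theorem~\ref{counter} by a Klein combination. The idea of combining a group with the fibres of a rational map is due to Bullett \cite{Bul}. We need only a version on the circle $\mathbb S=\PP^1(\RR)$. Lengths and derivatives are taken in a visual metric. Put
\[
B_2(t)=t-\frac1t,\qquad B_3(t)=t-\frac1{t-1}-\frac1{t+1}.
\]
Each is a proper map of $\HH$ onto itself and a covering of $\mathbb S$. Their zeros are $\pm1$ and $0,\pm\sqrt3$ respectively.

Let $B(t)=B_k((t-x)/\epsilon)$, with $k\in\{2,3\}$, $x\in\RR$ and $\epsilon>0$. Let $I$ be the half-open interval from the smallest zero of $B$ (included) to the largest (excluded). Each fibre of $B$ on $\mathbb S$ has exactly one point outside $I$. Let $\sigma:I\to\mathbb S\setminus I$ send a point to that point of its fibre.

The map $\sigma$ sends the zeros of $B$ in $I$ to the right endpoint of $I$. It sends each remaining open subinterval diffeomorphically onto $\mathbb S\setminus\overline I$, and $\inf|\sigma'|>0$. By scaling, for a fixed neighbourhood $I^+$ of $x$, we have $|\sigma'|\gg\epsilon^{-2}$ wherever $\sigma\notin I^+$.

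A \emph{projection} for an equivalence relation on $\mathbb S$ is a smooth covering map $p:O\to F$ such that:
\begin{itemize}
\item $O$ is open, dense and a union of classes;
\item $F\ne\mathbb S$ is an open subset of $O$;
\item $p$ is constant on classes, is the identity on $F$, and has $\inf|p'|>0$.
\end{itemize}

\begin{lem}\label{combine}
Suppose that a relation $\sim$ has a projection $p:O\to F$, and let $x\in O\cap\RR$. For small $\epsilon$, the relation generated by $\sim$ and the fibres of $B$ has a projection onto $\widehat F=F\setminus p(\overline I)$.
\end{lem}

\begin{proof}
Fix a compact interval $I^+\subset O$ around $x$, and take $\overline I$ in its interior. The map $p$ is injective on $I^+$. On $A=p^{-1}(p(I))$ define
\[
T=\sigma\circ(p|_I)^{-1}\circ p .
\]
We have $\inf|T'|>0$. If both $z$ and $Tz$ lie in $A$, then $Tz\notin I^+$. So, for small $\epsilon$, we have $|T'(z)|\ge2$ at all such points.

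Given $z\in\mathbb S$, apply $T$ as long as the point stays in $A$. Let $\widehat O$ be the set of $z$ for which the process stops at a point $z^*\in p^{-1}(\widehat F)$, and put $\widehat p(z)=p(z^*)$. The outcome is the same for $\sim$-equivalent points. It is also the same for $z\in I$ and $\sigma z=Tz$. So $\widehat O$ is a union of classes of the new relation, and $\widehat p$ is constant on classes. It is the identity on $\widehat F$.

Remove from $A$ the points having the same image under $p$ as a zero of $B$, and call the resulting open set $A^\circ$. An orbit through a removed point stops at the right endpoint of $I$. So the orbits of points of $\widehat O$ stay in $A^\circ$ until they stop. Since $T:A^\circ\to\mathbb S\setminus\overline I$ is a covering, $\widehat O$ is open and $\widehat p$ is a covering of $\widehat F$. Along an orbit every step but the last expands, so $\inf|\widehat p\,'|>0$.

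Suppose that a nonempty open interval $W$ misses $\widehat O$. It meets $O$ and misses $p^{-1}(\widehat F)$, so it lies inside one of the compact intervals making up $p^{-1}(p(\overline I))$. It contains no removed point, because $T$ sends nearby points into $p^{-1}(\widehat F)$. So $W\subset A^\circ$, and $T(W)$ is again an open interval missing $\widehat O$. Hence $T(W)\subset A$ and $|T(W)|\ge2|W|$. Iterating gives a contradiction. So $\widehat O$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $\Gamma_0$ be of the second kind. We may assume that it is nontrivial. Use the visual metric from a point with trivial stabilizer. Let $O_0$ be the set of points $z\in\mathbb S$, outside the limit set, for which a unique $\gamma\in\Gamma_0$ maximizes $|\gamma'(z)|$. Put $p_0(z)=\gamma z$. This is a projection $O_0\to F_0$ for the orbit relation of $\Gamma_0$, with $|p_0'|\ge1$.

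Apply Lemma~\ref{combine} once with $B_3$, and call the resulting rational map $B$. Then apply it infinitely often with $B_2$, at points $x_m$ accumulating everywhere on $\mathbb S$ and with $\epsilon_m\to0$. The fibres added at such a step are the orbits of the half-turn about $x_m+\ii\epsilon_m$. Let $\Gamma$ be generated by $\Gamma_0$ and these half-turns.

Take the parameters $\epsilon$ so small that the intersection $E$ of the successive sets $F$ has positive measure. Distinct points of $E$ are inequivalent for the relation generated by $\Gamma$ and the fibres of $B$. Split $E$ into four Borel sets of positive measure. Their saturations are disjoint Borel sets. Let $u_1,\dots,u_4$ be their harmonic measures.

Each $u_a$ is $\Gamma$-invariant. It is also the composite of $B$ with a harmonic function, namely the harmonic measure of the image of the set under $B$. The functions $u_1,u_2,u_3$ are linearly independent modulo constants, as their boundary values show. So the holomorphic forms $\partial u_1,\partial u_2,\partial u_3$ are linearly independent over $\RR$, and they cannot all lie on one complex line. Hence some ratio $f=\partial u_a/\partial u_b$ is nonconstant. It is $\Gamma$-invariant and is a meromorphic function of $B$.

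The group $\Gamma$ is discrete. Otherwise its closure would contain a one-parameter subgroup preserving $f$, and $f$ would be constant. It is of the first kind, because the centres of the half-turns accumulate everywhere on $\mathbb S$.

Finally, take an irreducible component of the curve $B(t_1)=B(t_2)$ other than the diagonal. It meets $\HH^2$, and there $f(t_1)=f(t_2)$. If $t_2$ were a M\"obius function of $t_1$, the cubic map $B$ would be a cyclic Galois cover and would have only two critical points. But $B_3'(t)=(t^4+3)/(t^2-1)^2$ has four distinct zeros.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384, to appear in Ann. of Math.

\bibitem{Bul} S. Bullett, \emph{A combination theorem for covering correspondences and an application to mating polynomial maps with Kleinian groups}, Conform. Geom. Dyn. 4 (2000), 75--96.

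\bibitem{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax--Lindemann--Weierstrass with derivatives and the genus 0 Fuchsian groups}, Ann. of Math. 192 (2020), 721--765.

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004, 431--444.

\bibitem{Gui} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

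\bibitem{KUY} B. Klingler, E. Ullmo and A. Yafaev, \emph{The hyperbolic Ax--Lindemann--Weierstrass conjecture}, Publ. Math. IH\'ES 123 (2016), 333--360.

\bibitem{LM} F. Labourie and S. Mozes, \emph{The topological Ax--Lindemann theorem for the complex hyperbolic space}, arXiv:2609.06440.

\bibitem{Mak} N. Makarov, \emph{Probability methods in the theory of conformal mappings}, Leningrad Math. J. 1 (1990), 1--56.

\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019), 945--978.

\bibitem{Nish} K. Nishioka, \emph{A conjecture of Mahler on automorphic functions}, Arch. Math. 53 (1989), 46--51.

\bibitem{Pan} W. Pan, \emph{Joining measures for horocycle flows on abelian covers}, arXiv:1607.03264.

\bibitem{Pila} J. Pila, \emph{Modular Ax--Lindemann--Weierstrass with derivatives}, Notre Dame J. Form. Log. 54 (2013), 553--565.

\bibitem{Schmidt} W. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. 123 (1966), 178--199.

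\bibitem{Tsuji} M. Tsuji, \emph{Potential theory in modern function theory}, Maruzen, 1959.

\bibitem{Yang} L. Yang, \emph{Equidistribution of expanding translates of curves in homogeneous spaces with the action of $(\mathrm{SO}(n,1))^k$}, arXiv:1706.01051.

\end{thebibliography}

\end{document}
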